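# Ulrich sheaves on complex surfaces, and determinantal equations for all parametrized surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complex projective surface that is not of general type carries an Ulrich sheaf, in every embedding and with arbitrary singularities. The same holds for a surface of general type whose degree exceeds four times its canonical volume. For parametrized surfaces with arbitrary base points we bound the rank by a cubic polynomial in the degree of the parametrization. For birationally parametrized tensor product surfaces of bidegree $(a,b)$ with $b\le 4$, the implicit equation itself is the Pfaffian of a matrix of linear forms.

## 1. Introduction

We work over $\mathbb C$. Schenck, Seceleanu and Validashti [SSV] begin with a central problem of geometric modeling: to find equations, "determinantal or close to it", for the image of a surface under a regular or rational map. They treat base-point-free maps $\mathbb P^1\times\mathbb P^1\to\mathbb P^3$ of bidegree $(2,1)$. They ask what happens for other bidegrees, with base points, and for other source surfaces.

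The problem has an intrinsic form. Call a sheaf *acyclic* if all its cohomology vanishes, including $H^0$. A nonzero coherent sheaf $\mathcal E$ on an integral surface $Y\subset\mathbb P^N$ is *Ulrich* if $\mathcal E(-1)$ and $\mathcal E(-2)$ are acyclic. By Eisenbud–Schreyer–Weyman [ESW], an Ulrich sheaf of rank $r$ expresses the $r$-th power of the Chow form of $Y$ as a determinant of linear forms. For $N=3$ the Chow form is the implicit equation. They asked whether Ulrich sheaves always exist, and of what rank.

### Previous results

*Implicitization.* Without base points, square matrices of linear and quadratic forms give the implicit equation [CGZ, LCS]. With local complete intersection base points, it is the determinant of a complex [BJ, Bo, BC], and of a single matrix under further hypotheses [BCD]. The approach of [SSV] is developed further in [We]. Pfaffian formulas for simple base points are in [ESW, §6]. Some power of any form is a linear determinant [BH], but that construction gives an exponent exponential in the number of terms.

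*Existence of Ulrich sheaves.* In characteristic zero the known cases include:

- minimal surfaces of Kodaira dimension zero [Be2, Fa];
- geometrically ruled surfaces [ACM];
- rational surfaces with an anticanonical pencil [Ki];
- certain regular surfaces with $h^1(\mathcal O(H))=0$ [Ca1, Ca2];
- sufficiently large multiples of a fixed polarization on a smooth surface [CH].

To my knowledge, existence for arbitrary polarizations was open even for smooth rational surfaces.

Anghel [An] recently showed that existence on a smooth polarized surface forces $H^2\ge K^2-8\chi(\mathcal O)$, and found surfaces of general type violating this. In contrast, Pine [Pi] proved existence on every smooth polarized surface in positive characteristic.

### New results

Let $\operatorname{vol}(X)$ be $K^2$ of the minimal model if $X$ is of general type, and $0$ otherwise.

**Theorem A.** *Let $X$ be a smooth projective surface and $H$ a base-point-free divisor with*
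$$H^2>4\operatorname{vol}(X).$$
*Then there is a nonzero vector bundle $E$ on $X$ such that $E$ and $E(-H)$ are acyclic.*

The divisor $H$ need not be ample, so the theorem applies to resolutions of singularities.

**Corollary.** *Let $Y\subset \mathbb P^N$ be an integral surface with resolution $X$. If $X$ is not of general type, or more generally if $\deg Y>4\operatorname{vol}(X)$, then $Y$ carries an Ulrich sheaf. In particular, a power of its Chow form is a determinant of linear forms, and its homogeneous coordinate ring has a graded maximal Cohen–Macaulay module.*

This settles the existence problem for all surfaces of Kodaira dimension at most one. In general type, the dependence on the volume is correct up to a constant: the ball quotient in [An] has $H^2=\frac7{144}\operatorname{vol}(X)$ and no Ulrich bundle.

Next, let $\varphi:\mathbb P^2\dashrightarrow Y\subset\mathbb P^N$ be a dominant rational map of degree $e$ onto a surface, given by forms of degree at most $d$. **No assumption is made on the base points.** Parametrizations of bidegree $(a,b)$ are included, with $d=a+b$. If $N=3$, let $\Phi$ be the equation of $Y$.

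**Theorem B.** *For every even $R\ge d(d+1)(d+2)$, the surface $Y$ carries an Ulrich sheaf of rank $eR$. If $N=3$, then $\Phi^{eR}$ is the determinant of a matrix of linear forms.*

**Theorem C.** *Suppose that $d\le7$, or that $\varphi$ has bidegree $(a,b)$ with $b\le4$ and $a$ arbitrary. Then $Y$ carries an Ulrich sheaf of rank $2e$. If $N=3$, then $\Phi^e$ is the Pfaffian of a skew-symmetric matrix of linear forms.*

Theorem C covers all bicubic and biquartic patches. "Pfaffian" cannot be replaced by "determinant". The map $(s,u)\mapsto(s,u,s^3+u^2)$ parametrizes the cubic surface with an $E_6$ singularity, which is not a linear determinant [Do, §9.3].

I do not prove that rank two suffices on every rational surface, a possibility raised in [Be2]. Nor do I claim that the constant $4$ is optimal.

### Method

Pine's bundles in characteristic $p$ are Frobenius direct images of rank two bundles, of the kind constructed in [CH]. We start from that construction and lift to characteristic zero. The obstruction space is dual to a space of differential operators. On ruled surfaces it vanishes. On other surfaces it can be large, and we remove its nonscalar part using Miyaoka's semipositivity theorem and an extension of many different direct images. Theorem B then follows from Walter's irreducibility theorem and a bound of Derksen and Makam. Theorem C is a direct deformation argument, in the spirit of [Fa].

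### Conventions

Write $K=K_X$, and $\operatorname{ad}U$ for the sheaf of trace-free endomorphisms of $U$. A bundle on $\mathbb P^1$ is *balanced* if the degrees of its summands differ by at most one. A family of bundles over a smooth irreducible base is *complete* if its Kodaira–Spencer maps surject onto $H^1(\mathcal End\,U)$, or onto $H^1(\operatorname{ad}U)$ if the determinant is fixed. We use two standard facts.

**(G1)** At a general point of a flat family over a smooth base, $h^0$ is locally constant. Hence every section extends along every tangent vector to the base.

**(G2)** Let $\Gamma$ be a smooth rational curve. Suppose a complete family satisfies $H^2(\mathcal End\,U(-\Gamma))=0$, with $\operatorname{ad}U$ in place of $\mathcal End\,U$ if the determinant is fixed. Then its restriction to $\Gamma$ is complete, so the general member is balanced on $\Gamma$.

## 2. From acyclic bundles to matrices

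**Lemma 1.** *Let $\varphi:X\to Y\subset\mathbb P^N$ be a surjective morphism of degree $e$ from a smooth projective surface onto a surface, and let $\mathcal O(H)=\varphi^*\mathcal O(1)$. Let $E$ be a bundle of rank $R>0$ with $E$ and $E(-H)$ acyclic. Then $\mathcal E=\varphi_*E(H)$ is Ulrich of rank $eR$.*

*If $N=3$, then $\mathcal E$ is the cokernel of a square matrix $M$ of linear forms with $\det M=\Phi^{eR}$. If moreover $R=2$ and $\det E=K+H$, then $M$ can be chosen skew-symmetric.*

*Proof.* Take a finite linear projection $\psi:Y\to\mathbb P^2$. The twists of $\mathbf R(\psi\varphi)_*E(H)$ by $-1$ and $-2$ are acyclic. By Beilinson's theorem this complex is a direct sum of shifts of $\mathcal O_{\mathbb P^2}$. The higher direct images are torsion, so they vanish. Thus $\mathcal E$ is Ulrich, and it has a linear resolution by [ESW, §2]. For $N=3$ this gives $M$.

If $R=2$ and $\det E=K+H$, the wedge product and the trace give a skew pairing $\mathcal E\otimes\mathcal E\to\omega_Y(3)$. By Grothendieck duality it identifies $\mathcal E$ with $\mathcal Hom(\mathcal E,\omega_Y(3))$. An arithmetically Cohen–Macaulay sheaf on an integral hypersurface with such a pairing has a skew-symmetric minimal presentation [Be1, Theorem B]. ∎

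The Corollary follows from Theorem A and this lemma.

The matrix also detects singularities, another theme of [SSV]. If the fibre over $y$ is finite, then
$$\operatorname{corank}M(y)=R\cdot\operatorname{length}\varphi^{-1}(y).$$
For birational $\varphi$, such a point is therefore singular on $Y$ exactly when the corank exceeds $R$.

## 3. A rank two bundle to start from

Sections 3–6 prove Theorem A. The case $X=\mathbb P^2$ is in [ESW], and we exclude it. If $X$ is birationally ruled, fix a morphism onto a curve with a smooth fibre $f\cong\mathbb P^1$. Otherwise put $f=0$.

**Lemma 2.** *There is a rank two bundle $U$ with $\det U=K+H$ such that:*

1. $H^2(\operatorname{ad}U)=0$;
2. *$H^1(U(jH))=H^2(U(jH))=0$ for $j\gg0$;*
3. *in the ruled case, $U|_f$ is balanced.*

The main issue is (2) when $H$ contracts curves. Compare the study of generic line bundles on exceptional cycles in [NN].

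*Proof.* **Reduction to one cycle.** Let $\psi:X\to\bar X$ be the birational part of the Stein factorization of the map given by $|H|$. Let $C_i$ be its exceptional curves. Their intersection form is negative definite, so some effective exceptional divisor $Z_0$ has $Z_0\cdot C_i<0$ for all $i$. If there are no such curves, take $Z_0=0$.

The sheaf $\mathcal O_{Z_0}$ has a filtration whose quotients are line bundles on the $C_i$. Choose $j_0\ge1$ so that each quotient has a nonzero section after twisting by $-jZ_0$, for every $j\ge j_0$. Put $Z=j_0Z_0$.

Suppose $H^1(U|_Z)=0$. Then $H^1(U|_{C_i})=0$ for all $i$, and hence $H^1(U(-jZ_0)|_{Z_0})=0$ for $j\ge j_0$. Thus $H^1(U|_{jZ_0})=0$ for all $j$, and $R^1\psi_*U=0$ by formal functions. Serre vanishing on $\bar X$ gives (2). So it suffices to obtain (1), (3) and $H^1(U|_Z)=0$.

**An unobstructed family.** Put $A=K+Z+f$. Choose divisors $L_1,L_2$ with
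$$L_1+L_2=K+H,\qquad H^0(L_1-L_2+A)=0.$$
Let $\Sigma$ be a large set of general points. No nonzero section of $A$, $L_2-L_1+A$ or $L_2-L_1+K$ vanishes at $|\Sigma|-1$ of them. The Serre construction [HL, Theorem 5.1.1] gives a bundle
$$0\to\mathcal O(L_1)\to U_0\to I_\Sigma(L_2)\to0.$$

Let $a:U_0\to U_0(A)$ be any map. The induced map $\mathcal O(L_1)\to I_\Sigma(L_2+A)$ is zero, so $a$ acts on $\mathcal O(L_1)$ by some $c\in H^0(A)$. Then $a-c$ factors through a map $I_\Sigma(L_2)\to U_0(A)$, which extends to $\mathcal O(L_2)$. This extension is zero, because $H^0(I_\Sigma(A))=H^0(L_1-L_2+A)=0$. So $a$ is scalar. By Serre duality,
$$H^2(\operatorname{ad}U_0(-D))=0\qquad(0\le D\le Z+f).\tag{3.1}$$
In particular $U_0$ lies in a complete family with fixed determinant. Let $U$ be its general member. It satisfies (3.1), hence (1), and it satisfies (3) by (G2).

**Vanishing on $Z$.** Suppose $H^1(U|_Z)\ne0$. Choose $0<D\le Z$ minimal with $H^1(U|_D)\ne0$. Duality gives a nonzero map $\eta:U\to\omega_D$. If $\eta$ vanished along a component $C_i$ of $D$, it would factor through $\omega_{D-C_i}$, contradicting minimality. Therefore
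$$\operatorname{ad}U|_D\to U^\vee\otimes\omega_D,\qquad a\mapsto\eta\circ a,$$
has cokernel of finite length. Together with (3.1), this shows that $H^1(\operatorname{ad}U)\to H^1(U^\vee\otimes\omega_D)$ is surjective.

This map is the obstruction to extending $\eta$. It is zero by (G1), since there are only finitely many possible $D$. Hence $H^1(U^\vee\otimes\omega_D)=0$, so $H^0(U|_D)=0$ and $\chi(U|_D)<0$. But
$$\chi(U|_D)=(K+H)\cdot D-D\cdot(D+K)=-D^2>0,$$
a contradiction. ∎

**Lemma 3.** *If $X$ is not birationally ruled, there are a smooth very ample curve $C$ and an integer $n\ge1$ such that $\Omega_X|_C$ is nef and*
$$4\,(K\cdot C+2/n)^2<(H^2)(C^2).\tag{3.2}$$

*Proof.* Let $K_0$ be the canonical class of the minimal model, and $A_0$ an ample class on it. Let $A_t$ be the pullback to $X$ of $K_0+tA_0$. As $t\to0^+$,
$$(K\cdot A_t)^2/A_t^2\longrightarrow K_0^2=\operatorname{vol}(X).$$
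This is clear if $K_0^2>0$ or $K_0\equiv0$. In the remaining case the numerator has order $t^2$ and the denominator has order $t$.

Perturbing $A_t$, we find an ample divisor $A$ with $4(K\cdot A)^2<(H^2)(A^2)$. Miyaoka's theorem [Mi] says that on a non-uniruled surface, $\Omega_X|_C$ is nef for general $C\in|mA|$ with $m\gg0$. Finally take $n$ large. ∎

In this case fix a point $x\in C$. Since $\Omega_X|_C$ is nef, the line bundle $\mathcal L=\mathcal O(n)\otimes\mathcal O_C(x)$ on $\mathbb P(\Omega_X|_C)$ is ample.

## 4. Reduction modulo $p$, and lifting

Spread out all these data over a smooth finitely generated $\mathbb Z[\frac12]$-algebra $\Lambda\subset\mathbb C$. After localizing $\Lambda$, we may assume the following.

- The family $X_\Lambda$ is smooth and projective with geometrically connected fibres.
- Its relative Picard scheme is smooth along the identity section. This can be arranged because group schemes in characteristic zero are smooth.
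- In the ruled case, $f\cong\mathbb P^1$ remains a smooth fibre of a ruling. Otherwise $C$ remains smooth and very ample, and $\mathcal L$ remains ample.
- The conclusions of Lemma 2 hold on every fibre.

For the last item, part (2) needs only finitely many open conditions. Preserve three sections of $H$ without common zeros, and the vanishings $H^1(U((j+1)H))=H^2(U(jH))=0$ for one value of $j$. The Koszul complex of the three sections propagates these vanishings from $j$ to $j+1$.

Fix a closed point of $\operatorname{Spec}\Lambda$. Let $\mathbb F_{q_0}$ be its residue field and $k$ an algebraic closure.

**Lemma 4.** *Let $E$ be a vector bundle of rank $R$ on $X_{k'}$, for a field extension $k'/k$. Suppose that*

- *$E$ and $E(-H)$ are acyclic;*
- *$(\det E)^2\cong\mathcal O(R(K+H))$;*
- *$\operatorname{Hom}(E,E(K))=H^0(K)\cdot\mathrm{id}$.*

*Then $X$ carries a bundle $\tilde E$ of rank $R$ such that $\tilde E$ and $\tilde E(-H)$ are acyclic and $2c_1(\tilde E)\equiv R(K+H)$ numerically. In the ruled case, if $E|_f$ is balanced then so is $\tilde E|_f$.*

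*Proof.* By spreading out and specializing, assume $k'=k$. Let $(\hat\Lambda,\mathfrak m)$ be the completed strict henselization of $\Lambda$ at the chosen point.

Suppose $E$ has been lifted to $E_i$ over $\hat\Lambda/\mathfrak m^i$. The next obstruction is a class
$$o\in H^2(\mathcal End\,E)\otimes\mathfrak m^i/\mathfrak m^{i+1},$$
and $\operatorname{tr}(o)$ is the obstruction to lifting $\det E_i$. The line bundle $(\det E_i)^2(-R(K+H))$ is a deformation of the trivial bundle, so it lifts by smoothness of the Picard scheme. Hence $2\operatorname{tr}(o)=0$, and so $\operatorname{tr}(o)=0$.

The trace $H^2(\mathcal End\,E)\to H^2(\mathcal O)$ is Serre dual to $H^0(K)\to\operatorname{Hom}(E,E(K))$. It is therefore an isomorphism, even when $p$ divides $R$. Thus $o=0$.

Grothendieck's existence theorem now gives a lift over $\hat\Lambda$. Acyclicity and balancedness pass to the generic fibre by semicontinuity. The class $2c_1-R(K+H)$ has square zero and degree zero against an ample class, so it is numerically trivial. Finally, $\hat\Lambda$ is a domain containing $\Lambda$ with the cardinality of the continuum. It therefore embeds in $\mathbb C$ over $\Lambda$, and base change gives $\tilde E$. ∎

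## 5. Frobenius direct images, and the ruled case

In Sections 5 and 6 we work on $X_k$. Let $q$ be a large power of $q_0$, and let $F:X_k\to X_k$ be the $k$-linear $q$-Frobenius. It is finite, flat of degree $q^2$, and bijective on points. Also $F^*H=qH$ and $F^*K=qK$. Put
$$U_q=U\big(\tfrac{q-1}2H\big).$$
Then $\det U_q=K+qH$, the bundle $U_q$ has no higher cohomology, and
$$h:=h^0(U_q)=\tfrac14q^2H^2+O(q).\tag{5.1}$$

Consider tuples $\tau$ of pairs $(z_i,\lambda_i)$, where the points $z_i$ are distinct and $\lambda_i$ is a nonzero linear form on the fibre of $U_q$ at $z_i$. Define
$$V_\tau=\ker\Big(U_q\xrightarrow{(\lambda_i)}\bigoplus_i k_{z_i}\Big).$$
A general pair imposes one condition on any given nonzero space of sections. So $V_\tau$ is acyclic for a general tuple of length $h$.

**Lemma 5.** *Let $\tau$ be general of length $h$. Then $V_\tau$ has a flat deformation over $k[[t]]$ whose generic fibre $V$ is locally free with determinant $K+qH$. The bundle $F_*V$, of rank $2q^2$, satisfies the first two hypotheses of Lemma 4.*

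*Proof.* Choose an affine cover in which each $z_i$ lies in exactly one open set. Arrange that on this set $V_\tau\cong\mathcal O\oplus(x_1,x_2)$, where $x_1,x_2$ generate the ideal of $z_i$. Deform it there to the cokernel of
$$(x_1,x_2,t):\mathcal O\to\mathcal O^3.$$
On the other open sets take trivial deformations.

All these sheaves are locally free on overlaps. The obstructions to gluing them order by order, with fixed determinant, lie in $H^2(\operatorname{ad}U)=0$. Algebraize the resulting formal deformation. Its generic fibre $V$ is locally free, because the local models are locally free away from $x_1=x_2=t=0$.

By semicontinuity $V$ is acyclic. Since $V^\vee(K)\cong V(-qH)$, Serre duality shows that $V(-qH)$ is acyclic too. By the projection formula, $F_*V$ and $(F_*V)(-H)$ are acyclic. Duality for $F$ gives
$$(F_*V)^\vee(K)\cong F_*(V^\vee(K))\cong(F_*V)(-H).$$
Taking determinants gives the second hypothesis. ∎

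**Proposition 6.** *Theorem A holds for birationally ruled $X$. Moreover $E$ can be chosen of even rank $2r_0$, with $c_1(E)\equiv r_0(K+H)$ and $E|_f$ balanced.*

*Proof.* Take $V$ as in Lemma 5. The points $z_i$ avoid $f$, so $V|_f$ is balanced. Say its summands have degrees in $\{c,c+1\}$.

We have $F^{-1}(f)=qf$, and $f$ has trivial normal bundle. So $(F_*V)|_f=F_*(V|_{qf})$ is an iterated extension of $q$ copies of $(F|_f)_*(V|_f)$. On $\mathbb P^1$,
$$(F|_f)_*\mathcal O(m)=\bigoplus_{i=0}^{q-1}\mathcal O\big(\lfloor (m-i)/q\rfloor\big).$$
For $m\in\{c,c+1\}$, the integers $m-i$ lie in an interval of length $q$. Thus at most two consecutive degrees occur. The extensions split, and $(F_*V)|_f$ is balanced.

The bundle $F_*V$ is then balanced on the general fibre as well. Since $K\cdot f=-2$, we get $\operatorname{Hom}(F_*V,(F_*V)(K))=0$. Apply Lemma 4. ∎

## 6. Surfaces that are not ruled

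Now $F_*V$ need not satisfy the third hypothesis of Lemma 4: every section of $qK$ gives a map $F_*V\to(F_*V)(K)$. Put
$$W=F_*U_q,\qquad W_\tau=F_*V_\tau\subset W.$$
The inequality in Theorem A is used, through (3.2), in the following lemma.

**Lemma 7.** *For $q\gg0$ and a general tuple $\tau$ of length $h-1$,*
$$\operatorname{Hom}(W,W_\tau(K))=0.$$

*Proof.* For $0\le l\le2q-2$ put
$$G_l=\mathcal End\,U\otimes(\operatorname{Sym}^l\Omega_X)^\vee\otimes\mathcal O(qK).$$

**Step 1: a degree bound on $C$.** Apply Serre vanishing to the powers of $\mathcal L$, once for each residue of $l$ modulo $n$. For $l\gg0$ this gives
$$H^1\big(C,(\mathcal End\,U\otimes\operatorname{Sym}^l\Omega_X)|_C(\lfloor l/n\rfloor x)\big)=0.$$
By Serre duality and Riemann–Roch, line subsheaves of $(\mathcal End\,U\otimes\operatorname{Sym}^l\Omega_X)^\vee|_C$ have degree at most $l/n+c$. Here $c\ge0$ is an integer independent of $l$ and $q$, enlarged to cover the finitely many small $l$. So every line subsheaf of every $G_l|_C$ has degree at most
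$$\delta=\lceil q(K\cdot C+2/n)\rceil+c.$$
Note that $K\cdot C\ge0$, since $X$ is not ruled.

**Step 2: points that kill all sections.** For $0\le j\le J:=\lfloor\delta/C^2\rfloor$, no nonzero section of $G_l(-jC)|_C$ vanishes at $\delta-jC^2+1$ distinct points. By semicontinuity, the same holds for that many general points on a general curve $C_j\in|C|$. Choose such a curve and points for each $j$, with no chosen point on two of the curves.

A section of $G_l$ vanishing at all these points vanishes on $C_0$. After division by the equation of $C_0$ it vanishes on $C_1$, and so on. We are left with a section of $G_l(-(J+1)C)$. By Step 1 it vanishes to infinite order along $C$, so it is zero.

The number of points used is $\nu=\delta^2/(2C^2)+O(q)$. By (3.2) and (5.1), we have $2\nu\le h-1$ for $q\gg0$.

**Step 3: general pairs.** Identify $\mathbb P(U_q)$ with $\mathbb P(U)$. A pair $(z,\lambda)$ imposes on $\sigma\in H^0(G_l)$ the linear conditions $\lambda\circ\sigma(z)=0$. Consider the tuples in $\mathbb P(U)^{h-1}$, with repeated points allowed, whose conditions force $\sigma=0$ for every $l$. They form an open set. It is nonempty: use each of the $\nu$ points of Step 2 twice, with two independent forms $\lambda$. So a general $\tau$ belongs to it.

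**Step 4: symbols.** By the projection formula, a map $W\to W_\tau(K)$ is a map $\Theta:U_q\to V_\tau(qK)$ that is linear over the subsheaf $\mathcal O^q\subset\mathcal O$ of $q$-th powers. The diagonal ideal of $\mathcal O\otimes_{\mathcal O^q}\mathcal O$ is locally generated by two elements whose $q$-th powers vanish. Hence its $(2q-1)$-st power is zero, and $\Theta:U_q\to U_q(qK)$ is a differential operator of order at most $2q-2$.

Suppose $\Theta\ne0$ has exact order $l$. Its principal symbol is a nonzero section $\sigma\in H^0(G_l)$. For a local section $u\in\mathfrak m_z^lU_q$, the value $(\Theta u)(z)$ is obtained by applying $\sigma(z)$ to the leading term of $u$. Since $\Theta$ takes values in $V_\tau(qK)$, we get $\lambda_i\circ\sigma(z_i)=0$ for all $i$. This contradicts Step 3. ∎

### Proof of Theorem A

Fix $q$ as in Lemma 7. Put $\mathcal A=\operatorname{Hom}(W,W(K))$, and call the elements of $H^0(K)\cdot\mathrm{id}$ *scalars*. Let $s=1+\dim\mathcal A$.

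Choose general tuples $\tau_0,\dots,\tau_s$ of length $h$, and write $W_j=W_{\tau_j}$. Then
$$W/W_j=\bigoplus_{y\in S_j}k_y$$
for pairwise disjoint finite sets $S_j$. For $y\in S_j$, let $W_j^y\supset W_j$ be obtained by omitting the condition at $y$. Lemma 7 gives
$$\operatorname{Hom}(W,W_j^y(K))=0.\tag{6.1}$$

Let $i\neq j$. A map $W_i\to W_j^y(K)$ extends to a map $W\to W(K)$ of double duals. Since $W_i=W$ near $S_j$, the extension still takes values in $W_j^y(K)$. Therefore
$$\operatorname{Hom}(W_i,W_j^y(K))=\operatorname{Hom}(W_i,W_j(K))=0\qquad(i\ne j).\tag{6.2}$$

By Serre duality, $\operatorname{Ext}^2(W_j^y,W_0)=0$ for $j\ge1$. So the sequence $0\to W_j\to W_j^y\to k_y\to0$ gives a surjection
$$\partial_y:\operatorname{Ext}^1(W_j,W_0)\twoheadrightarrow\operatorname{Ext}^2(k_y,W_0)\cong W|_y.$$
The last identification uses a trivialization of $K$ at $y$.

**Choice of an extension.** For a point $y$ and a vector $w\in W|_y$, the condition $a(y)w\wedge w=0$ is linear in $a\in\mathcal A$. A given nonscalar $a$ violates it for general $(y,w)$. Hence $s$ general pairs $(y,w)$ cut $\mathcal A$ down to the scalars.

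Pick $y_j\in S_j$ for $1\le j\le s$. These points are general, and the maps $\partial_y$ are surjective. So general classes $\xi_j\in\operatorname{Ext}^1(W_j,W_0)$ have two properties:

- **(i)** $\partial_y\xi_j\ne0$ for all $y\in S_j$;
- **(ii)** if $a\in\mathcal A$ and $\partial_{y_j}\xi_j$ is an eigenvector of $a(y_j)$ for every $j$, then $a$ is a scalar.

Form the corresponding extension
$$0\to W_0\to E_0\to\bigoplus_{j=1}^sW_j\to0.$$

**Every map $a:E_0\to E_0(K)$ is a scalar.** By (6.2), $a$ preserves $W_0$ and acts diagonally on the quotient. It is determined by the induced maps $a_j:W_j\to W_j(K)$ for $0\le j\le s$, again by (6.2). These satisfy
$$a_0\xi_j=\xi_ja_j\quad\text{in }\operatorname{Ext}^1(W_j,W_0(K))\qquad(j\ge1).$$
Each $a_j$ extends to an element of $\mathcal A$. For $y\in S_j$, this extension acts on the quotient $k_y$ by a number $c_y$. Applying $\partial_y$ gives
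$$a_0(y)\,\partial_y\xi_j=c_y\,\partial_y\xi_j\qquad(j\ge1,\ y\in S_j).$$

By (ii), $a_0$ is a scalar. Subtract that scalar from $a$, so that $a_0=0$. By (i), every $c_y$ is now zero. Thus $a_j$ maps $W$ into $W_j(K)$, and $a_j=0$ by (6.1). So $a=0$, as required.

**Smoothing.** Lemma 5 gives flat deformations $\mathcal W_j$ of $W_j$ over $k[[t]]$. Their generic fibres are vector bundles satisfying the first two hypotheses of Lemma 4.

For $j\ge1$, (6.2) gives $\operatorname{Ext}^2(W_j,W_0)=0$. By Nakayama's lemma, $\operatorname{Ext}^2(\mathcal W_j,\mathcal W_0)=0$. Hence $\xi_j$ lifts to $\operatorname{Ext}^1(\mathcal W_j,\mathcal W_0)$, and we obtain a flat deformation of $E_0$.

Its generic fibre $E$ is a vector bundle. The first two hypotheses of Lemma 4 are preserved by extensions, so $E$ satisfies them. By semicontinuity $\dim\operatorname{Hom}(E,E(K))\le h^0(K)$, which gives the third. Lemma 4 completes the proof. ∎

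## 7. Parametrized surfaces: an effective bound

Remove common factors from the forms defining $\varphi$, and let $d$ be their degree. Choose a sequence of point blow-ups $\pi:X\to\mathbb P^2$, with at least one blow-up, that makes $\varphi$ a morphism. Let $L$ be the pullback of a line, and $D_i$ the total transforms of the exceptional curves. Infinitely near points are allowed. Then
$$H=dL-\sum m_iD_i,\qquad K=-3L+\sum D_i,\qquad m_i\ge0,\qquad\sum m_i^2<d^2.$$
The pencil $|L-D_1|$ is a ruling, with smooth fibre $f$. We use two published results.

**Walter's theorem** [Wa]. *Call a torsion-free sheaf $E$ on $X$ prioritary if $\operatorname{Ext}^2(E,E(-f))=0$. The stack of prioritary sheaves with given rank at least two and given Chern classes is smooth and irreducible, when nonempty.*

**The Derksen–Makam bound** [DM, Theorem 1.8]. *Let $A_1,\dots,A_m$ be $n\times n$ matrices. Suppose $\sum A_i\otimes T_i$ is invertible for some square matrices $T_i$ of some common size. Then for every $r\ge\max(1,n-1)$, it is invertible for some $r\times r$ matrices $T_i$.*

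To connect them, we describe the general prioritary bundle by matrix parameters that enter linearly. The construction combines a Gaeta-type resolution on the plane with elementary modifications, as in [Wa].

### An explicit family

Write $m_i-1=2k_i+\epsilon_i$ with $\epsilon_i\in\{0,1\}$. Put
$$D=\sum\epsilon_iD_i,\qquad \mathcal N=\mathcal O\Big(-\sum k_iD_i\Big),\qquad\mu=\sum\lfloor m_i^2/4\rfloor,\qquad\theta(t)=t^2-dt+\mu.$$
Since $4\mu<d^2$, we have $\theta(\lceil d/2\rceil)\le0$. Let $u$ be the largest integer with $\theta(u)\le0$, so that $1\le u\le d$. Set
$$\alpha=\theta(u+1)>0,\qquad\gamma=-\theta(u)\ge0,\qquad\beta=2-\alpha+\gamma.$$
Then $\alpha+\gamma=2u+1-d\le d+1$. With $\beta^\pm=\max(\pm\beta,0)$, define
$$P=\mathcal O((u-2)L)^{\alpha}\oplus\mathcal O((u-1)L)^{\beta^+},$$
$$Q'=\mathcal O((u-1)L)^{\beta^-}\oplus\mathcal O(uL)^{\gamma},\qquad Q=Q'\oplus\mathcal O_D.$$
Note that $\operatorname{rk}P=\max(\alpha,\gamma+2)\le d+2$. Let $\mathcal F_r$ be the family of sheaves
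$$E_g=\mathcal N\otimes\ker g,\qquad g:P^{\oplus r}\to Q^{\oplus r}\text{ surjective}.$$

**Lemma 8.** *For every $r\ge1$, $\mathcal F_r$ is a nonempty complete family of vector bundles. They have rank $2r$, determinant $r(K+H)$ and Euler characteristic $0$, and they satisfy $\operatorname{Ext}^2(E_g,E_g(-L))=0$. In particular they are prioritary.*

*Proof.* **Existence.** Maps $P\to Q'$ come from $\mathbb P^2$, where the bundle of such maps is globally generated. The ranks differ by two, so the degeneracy locus has expected codimension three. A general map is therefore surjective, with kernel $\pi^*G$ for a rank two bundle $G$.

The bundle $\pi^*G$ is trivial on $D$, and is a direct summand of $P|_D$. So some map $P\to\mathcal O_D$ is surjective on $\pi^*G$. This gives a surjection $P\to Q$, and direct sums handle all $r$. The kernels are locally free, because $Q$ has local projective dimension at most one.

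**Invariants.** It suffices to take $r=1$. We have
$$c_1(G)=2(u-1)-\alpha-\gamma=d-3,\qquad\chi(G(-u))=-\gamma=\theta(u).$$
By Riemann–Roch, $\chi(G(-t))=\theta(t)$ for all $t$, so $\chi(G)=\mu$. Consequently
$$c_1(E_g)=(d-3)L-\sum(2k_i+\epsilon_i)D_i=K+H,$$
$$\chi(E_g)=\mu-\sum k_i(k_i+1)-\sum\epsilon_i(k_i+1)=0.$$

**Cohomology of $D$.** Both $K+D$ and $K-D$ have negative degree on $L$, so $H^2(\mathcal O(-D))=H^2(\mathcal O(D))=0$. The first vanishing gives $H^1(\mathcal O_D)=0$. Since $h^0(\mathcal O(D))=\chi(\mathcal O(D))=1$, the second shows that $\mathcal O_D(D)$ is acyclic.

As $L$ is trivial on $D$, it follows that $\operatorname{Ext}^*(\mathcal O_D,\mathcal O(tL))=0$ for all $t$, and that $\operatorname{Ext}^{>0}(\mathcal O_D,\mathcal O_D)=0$. Also $\mathcal O(tL)$ has no higher cohomology for $t\ge-2$. Hence $\operatorname{Ext}^2(Q,P)=0$, and for $t\in\{0,1\}$,
$$\operatorname{Ext}^{>0}(P,P(-tL))=\operatorname{Ext}^{>0}(Q,Q(-tL))=\operatorname{Ext}^{>0}(P,Q(-tL))=0.$$

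**Deformations.** Put $E'=\ker g$, which is quasi-isomorphic to $[P^r\to Q^r]$. The vanishings above give $\operatorname{Ext}^2(E',E'(-L))=0$. Since $L-f$ is effective, $E'$ is prioritary.

They also give $\operatorname{Ext}^1(E',P)=0$ and $\operatorname{Ext}^1(Q,Q)=0$. So both maps in
$$\operatorname{Hom}(P^r,Q^r)\to\operatorname{Hom}(E',Q^r)\to\operatorname{Ext}^1(E',E')$$
are surjective. Up to sign, their composite is the Kodaira–Spencer map. ∎

### Proof of Theorem B

Let $\mathfrak M_r$ be the stack of prioritary vector bundles with rank $2r$, $c_1=r(K+H)$ and $\chi=0$. It is irreducible by Walter's theorem. By Lemma 8, $\mathcal F_r$ covers a dense open substack.

The bundle $E$ of Proposition 6 is balanced on $f$, and $(K+f)\cdot f=-2$. So $\operatorname{Hom}(E,E(K+f))=0$, and $E$ lies in $\mathfrak M_{r_0}$. Acyclicity is an open condition, so the general member of $\mathcal F_{r_0}$ is acyclic.

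The sheaves $P\otimes\mathcal N$ and $Q\otimes\mathcal N$ have no $H^2$, by Serre duality and intersection with $L$. Thus $E_g$ is acyclic exactly when the two maps
$$H^i(P\otimes\mathcal N)^{\oplus r}\xrightarrow{\ g\ }H^i(Q\otimes\mathcal N)^{\oplus r},\qquad i=0,1,\tag{7.1}$$
are isomorphisms. We have $\operatorname{Hom}(P^r,Q^r)=\operatorname{Hom}(P,Q)\otimes\operatorname{Mat}_r$. So each map has the form $\sum A_j\otimes T_j$, where the $A_j$ are independent of $r$ and the $T_j$ are arbitrary $r\times r$ matrices. The case $r=r_0$ shows that the $A_j$ are square and satisfy the hypothesis of Derksen–Makam.

It remains to bound their size. Each summand of $P$ is $\mathcal O(tL)$ with $-1\le t\le d-1$. We have
$$h^0(\mathcal N(tL))\le h^0(\mathcal O_{\mathbb P^2}(t))\le d(d+1)/2.$$
Riemann–Roch then gives
$$h^1(\mathcal N(tL))\le\sum k_i(k_i+1)/2\le d^2/8.$$
Both sizes are therefore at most $d(d+1)(d+2)/2$. For every $r$ at least this large, both maps (7.1) are isomorphisms for general $g$. So the general member of $\mathfrak M_r$ is acyclic.

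Finally, $E\mapsto E^\vee(K+H)$ preserves the Chern classes and the prioritary condition, so it is an involution of $\mathfrak M_r$. By irreducibility, $E$ and $E^\vee(K+H)$ are both acyclic for general $E$. By Serre duality, so is $E(-H)$. Apply Lemma 1 with $R=2r$. ∎

## 8. Pfaffians: proof of Theorem C

Keep the notation of Section 7. If $d\le7$, let $\Gamma$ be a general member of $|L|$. In the case of bidegree $(a,b)$, the coordinate lines on which $\varphi$ has degree at most $b$ form a pencil through a point of $\mathbb P^2$. Blow up that point first, and let $\Gamma$ be general in $|L-D_1|$.

Put $c=(K+H)\cdot\Gamma$. In both cases the hypothesis gives
$$(2K+H)\cdot\Gamma<\lfloor c/2\rfloor.\tag{8.1}$$
Indeed, $d-6<\lfloor(d-3)/2\rfloor$ for $d\le7$, and $b'-4<\lfloor(b'-2)/2\rfloor$ for $b'=H\cdot\Gamma\le4$.

Let $E$ be a very general member of $\mathcal F_1$, so that (G1) applies to all of its countably many twists by line bundles. By Lemma 8 and (G2),
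$$E|_\Gamma\cong\mathcal O(\lfloor c/2\rfloor)\oplus\mathcal O(\lceil c/2\rceil).$$

Suppose $E$ has a nonzero section. Saturating it gives
$$0\to\mathcal O(B)\to E\to I_Z(K+H-B)\to0,$$
with $B\ge0$ and $Z$ finite. Restricting to general $\Gamma$ and using (8.1), we get
$$\operatorname{Ext}^2(I_Z(K+H-B),E)^*=\operatorname{Hom}(E,I_Z(2K+H-B))=0.$$
Hence $\operatorname{Ext}^1(E,E)\to H^1(E(-B))$ is surjective. This map is the obstruction to extending the section of $E(-B)$, so it is zero by (G1) and completeness. Thus $H^1(E(-B))=0$, and
$$0<\chi(E(-B))=B^2-H\cdot B.$$

Put $\Delta=H-2B$. The last inequality says $\Delta^2>H^2>0$. Moreover $B\cdot\Gamma\le\lceil c/2\rceil$ and $K\cdot\Gamma\le-2$, so $\Delta\cdot\Gamma>0$. Since $\Gamma$ is nef, $\Delta$ lies in the same component of the positive cone as $H$. The Hodge index theorem gives
$$\Delta\cdot H\ge\sqrt{(\Delta^2)(H^2)}>H^2.$$
So $B\cdot H<0$. This is impossible, because $B$ is effective and $H$ is nef.

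Therefore $H^0(E)=0$. Since $E^\vee(K)\cong E(-H)$, we also have $H^2(E)=H^0(E(-H))^*=0$. As $\chi(E)=0$, the bundle $E$ is acyclic, and so is $E(-H)$ by duality. Lemma 1 gives the Ulrich sheaf. For $N=3$ it gives a skew-symmetric linear matrix $M$ with $\operatorname{Pf}M=\Phi^e$, after rescaling. ∎
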